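\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{cons}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
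\newcommand{\X}{\mathcal{X}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title{Strong Convergence of Bi-Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, the bi-matrix models of Skoufranis are shown to converge in operator norm and not only in moments. Independent Wigner matrices with finite fourth moments, or Haar unitary matrices, acting by both left and right multiplication are almost surely strongly asymptotically bi-free from arbitrary constant matrices. In particular, the left and right actions of independent Haar unitaries converge strongly to the left and right regular representations of the free group, which proves the random Akemann--Ostrand conjecture of Hayes, Jekel, and Kunnawalkam Elayavalli. Finally, the self-adjoint bi-free central limit distributions that are strong limits of matrices are determined.
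\end{abstract}

\maketitle

\section{Introduction}

Bi-free independence was introduced by Voiculescu in \cite{V2014} in order to study left and right actions on a free product simultaneously. Matrix models for it were found by Skoufranis in \cite{S2015}, where one member of a pair of random matrices acts on $\M_N(\bC)$ from the left and the other from the right. He proved that the moments of Gaussian pairs converge to those of bi-free central limit distributions with real non-singular covariance \cite[Theorems 4.10 and 4.11]{S2015}, and that Gaussian and Haar pairs are asymptotically bi-free from constant matrices \cite[Theorems 4.16 and 4.17]{S2015}. Gao \cite{G2018} later treated singular covariances and non-Gaussian entries having all moments. These results concern moments only.

In free probability much more is known. Haagerup and Thorbj{\o}rnsen \cite{HT2005} proved that the operator norms of polynomials in independent Gaussian matrices converge, and constant and Haar unitary matrices were added in \cite{M2012,CM2014}. For a left and a right family that are \emph{independent} of each other, such strong convergence was established in \cite{BC2022,BoC2023,MdlS2024,P2024,CGvH2024}. Constant matrices on the same tensor leg as the random ones were considered by Parraud \cite{P2024}, but only after an amplification of growing size.

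The situation of interest in bi-free probability is the one where the \emph{same} matrices act on both sides. Here polynomials in the operators $U_k\otimes\overline{U_k}$ are understood by \cite{H2007,BoC2024}. For general polynomials in $U_k\otimes 1$ and $1\otimes U_k^t$, Hayes, Jekel, and Kunnawalkam Elayavalli recently conjectured that the only outliers come from polynomials in the $U_k$ themselves \cite[Conjecture 1.1]{HJK2026}. Some caution is warranted, as matrices with fermionic entries, which also appear in \cite{S2015}, fail to converge strongly \cite{Sh2026}.

The goal of this paper is to prove strong asymptotic bi-freeness. Our main result, Theorem \ref{thm:main}, says that the left and right actions of independent Wigner matrices and of constant matrices converge strongly to Voiculescu's bi-free product whenever the constant matrices do so on their own. That hypothesis is necessary, and it holds along a subsequence for every bounded sequence of constant matrices. The conjecture just mentioned follows from the case without constant matrices. The remaining six sections are arranged as follows.

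Section \ref{sec:background} describes the models and their limits and states the main theorem. In Section \ref{sec:pairings}, the pair partitions in Wick's formula are sorted into classes on which they are piecewise bi-non-crossing. The reduction used is the familiar passage from a map to its scheme (see \cite{CMS2009}).

In Section \ref{sec:fock}, the sum over each class is written as a matrix coefficient of a product of the Fock space bi-matrix models of \cite[Section 5]{S2015}. This bounds the Gaussian norm by the Fock space norm for arbitrary constant matrices. Comparing with a free model of the same size is an idea from \cite{BBvH2023}, and controlling crossings by operator inequalities has precedent in \cite{B2001,BoC2023,P2024}.

The Fock space bound is not sharp. The Toeplitz algebra tools needed to remove the excess are developed in Section \ref{sec:toeplitz}. They are two-sided relatives of arguments in \cite[Section 4.6]{BO2008}, in Shlyakhtenko's appendix to \cite{M2012}, and in \cite{GK2026}.

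The main theorem is proved in Section \ref{sec:proof}, along with its consequences for central limit distributions and Haar unitaries. Finally, Section \ref{sec:range} shows that a self-adjoint bi-free central limit distribution is a strong limit of matrices exactly when its left-left and right-right covariances are real.

\section{Background and the Main Theorem}
\label{sec:background}

\subsection*{Random Pairs of Matrices}
Let $\tr=\frac1N\Tr$, and let $L^2_N$ be $\M_N(\bC)$ with the inner product $\langle Z,Z'\rangle=\tr(Z'^*Z)$. Define operators on $L^2_N$ by
\[
L(A)Z=AZ,\qquad R(A)Z=ZA,\qquad \Pi_NZ=\tr(Z)I_N .
\]
The state used in \cite{S2015} for random pairs of matrices is the expectation of $T\mapsto\langle TI_N,I_N\rangle$.

A sequence of tuples of operators \emph{converges strongly} to a tuple if the norm of every $*$-polynomial converges to the norm of that polynomial in the limit. Equivalently, for each free ultrafilter $\omega$ on $\bN$, the tuple induced on the Hilbert space ultraproduct generates a C$^*$-algebra canonically isomorphic to that of the limit. We always include $\Pi_N$ in our tuples. Since $\Pi_NT\Pi_N=\langle TI_N,I_N\rangle\Pi_N$, strong convergence then includes convergence of all moments.

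\begin{defn}
A \emph{Wigner matrix} is $X(N)=N^{-1/2}[x_{ij}]_{i,j\le N}$, where $x_{ji}=\overline{x_{ij}}$ and the variables $(x_{ij})_{i\le j}$ are independent. The $x_{ii}$ are identically distributed with finite variance. The $x_{ij}$ with $i<j$ are copies of a variable $x$ with independent real and imaginary parts such that $\bE x=0$, $\bE|x|^2=1$, and $\bE|x|^4<\infty$.
\end{defn}

Real symmetric matrices are included. Note that $\theta=\bE x^2$ lies in $[-1,1]$.

\subsection*{The Bi-Free Product}
We write $\F(H)$ for the full Fock space, $\Omega$ for its vacuum, $P_\Omega$ for the vacuum projection, and $l(h),r(h)$ for the left and right creation operators. The projection onto a unit vector $\xi$ is denoted $\Pi_\xi$.

\begin{cons}
\label{cons:product}
Let $K$ be a Hilbert space with a unit vector $\xi$ and self-adjoint operators $d^\ell_j,d^r_j$. Let $e_1,\ldots,e_m$ be the standard basis of $\bC^m$, and put
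\[
\K=\bigoplus_{n\ge0}K\otimes(\bC^m\otimes K)^{\otimes n},\qquad
L_k\eta=\xi\otimes e_k\otimes\eta,\qquad R_k\eta=\eta\otimes e_k\otimes\xi .
\]
In each summand, $d_j^\ell$ acts on the first copy of $K$ and $d_j^r$ on the last. We identify $K$ with the summand $n=0$, and set $s_k^\ell=L_k+L_k^*$ and $s^r_k=R_k+R_k^*$.
\end{cons}

Splitting each $K$ as $\bC\xi\oplus\xi^\perp$ and deleting the $\xi$'s identifies $\K$ with the free product of $(K,\xi)$ and $m$ copies of $(\F(\bC),\Omega)$, carrying the left and right actions of \cite{V2014}. Thus the pairs $(s^\ell_k,s^r_k)$ and the family $(\{d_j^\ell\},\{d^r_j\})$ are bi-free with respect to $\xi$. If $K=L^2(A,\tau)$ with left and right multiplications, then $\K=L^2(A*\Gamma_m)$ with left and right multiplications, where $\Gamma_m$ is generated by $m$ free semicircular variables.

\begin{thm}
\label{thm:main}
Let $X_1(N),\ldots,X_m(N)$ be independent Wigner matrices, and let $\{D_j(N)\}$ be a finite, possibly empty, family of constant self-adjoint matrices. Suppose $(L(D_j(N)),R(D_j(N)),\Pi_N)$ converges strongly to $(d_j^\ell,d_j^r,\Pi_\xi)$ on $K$. Then, almost surely,
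\[
\big(L(X_k(N)),\,R(X_k(N)),\,L(D_j(N)),\,R(D_j(N)),\,\Pi_N\big)\longrightarrow\big(s_k^\ell,\,s_k^r,\,d_j^\ell,\,d_j^r,\,\Pi_\xi\big)
\]
strongly, where the limit acts on $\K$.
\end{thm}

\begin{rem}
Here $N$ may run through any infinite subset of $\bN$. Every norm-bounded sequence of constant matrices satisfies the hypothesis along a subsequence: choose one along which the norms of all polynomials converge, and take for $K$ an ultraproduct of the $L^2_N$. The fourth moment cannot be dropped, since without it $\|X_k(N)\|$ is almost surely unbounded \cite[Chapter 5]{BS2010}.
\end{rem}

Throughout, $\cP$ denotes the free unital $*$-algebra with one self-adjoint generator for each entry of the tuples in Theorem \ref{thm:main}. The values of $P\in\cP$ on the left and right tuples in that theorem are denoted $P_N$ and $P^\K$ respectively.

\section{Structure of Signed Pairings}
\label{sec:pairings}

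Fix $q,\nu\ge1$ and let $n=2\nu q$. The elements of $\{1,\ldots,n\}$ are called \emph{slots}, and their usual order is called \emph{time}. Cut the slots into $q$ consecutive \emph{blocks} of length $2\nu$. The first $\nu$ slots of each block are \emph{left} and the others are \emph{right}. Let $\prec$ be the usual order of bi-free probability: left slots in increasing time, followed by right slots in decreasing time. The words interval, consecutive, and crossing refer to $\prec$.

\begin{defn}
A \emph{signed pairing} $\pi$ is a pair partition of a set $V=\{x_1\prec\cdots\prec x_{2e}\}$ of slots in which each pair is declared \emph{straight} or \emph{twisted}. Give each $x\in V$ two ends $x^-$ and $x^+$. The \emph{corners} join $x_i^+$ to $x_{i+1}^-$ cyclically, and the corner from $x_{2e}$ to $x_1$ is the \emph{root}. A straight pair $\{x,y\}$ joins $x^\pm$ to $y^\mp$, and a twisted pair joins $x^\pm$ to $y^\pm$. The resulting cycles are the \emph{faces}. If there are $f$ of them, with $f=1$ when $e=0$, we put $\gamma(\pi)=e+1-f$.
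\end{defn}

An interval of $V$ is \emph{planar} if it is a union of pairs of $\pi$ that are straight and mutually non-crossing. The union of two overlapping or adjacent planar intervals is planar. The \emph{core} of $\pi$ is what remains when all planar intervals are deleted. It has no straight pair of consecutive points.

For pairs $\{x\prec y\}$ and $\{x'\prec y'\}$ of the core, we say the second \emph{follows} the first if $x'$ is the successor of $x$ in the core and one of the following holds:
\begin{itemize}
\item both pairs are straight and $y'$ is the predecessor of $y$ in the core;
\item both pairs are twisted and $y'$ is the successor of $y$ in the core.
\end{itemize}
A pair has at most one follower and follows at most one pair, so the core splits into maximal chains.

A twisted pair $\{x\prec y\}$ has \emph{phase} $1$ if both slots are left and phase $4$ if both are right. Otherwise it has phase $2$ or $3$ according as $x$ is earlier or later in time than $y$. The phase is non-decreasing along a chain. Cut each twisted chain wherever the phase changes. The resulting pieces, together with the straight chains, are the \emph{ribbons} of $\pi$. Let $b(\pi)$ be their number.

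\begin{lem}
\label{lem:ribbons}
If the core of $\pi$ is empty then $\gamma(\pi)=0$. Otherwise $\gamma(\pi)\ge1$. In both cases $b(\pi)\le12\gamma(\pi)$.
\end{lem}
\begin{proof}
Deleting a straight pair of consecutive points lowers both $e$ and $f$ by one. We may therefore assume that $\pi$ is its own core and is non-empty. Then every face avoiding the root has at least two corners. Let $f_2$ be the number of such faces with exactly two. Counting corners gives $2e\ge1+2f_2+3(f-1-f_2)$, that is, $f_2\ge e+1-3\gamma(\pi)$.

Consider one of these $f_2$ faces, with corners $(x,x')$ and $(y,y')$ and $x\prec y$. Either $\{x,y'\}$ and $\{x',y\}$ are straight pairs, or $\{x,y\}$ and $\{x',y'\}$ are twisted pairs. In both cases $x'\neq y$, and the second pair follows the first. Different faces give different instances of following. Hence there are at most $e-f_2\le3\gamma(\pi)-1$ chains, and each yields at most four ribbons.
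\end{proof}

\begin{defn}
The \emph{skeleton} $\Sigma$ of $\pi$ records, for each ribbon, whether it is straight or twisted, its first pair $\{x\prec y\}$, and its last pair $\{x'\prec y'\}$. These pairs and their slots are called \emph{special}. The set of all slots is partitioned into \emph{regions} of three kinds.
\begin{enumerate}
\item Each special pair is a region, whose two \emph{halves} are its two slots.
\item For each ribbon with more than one pair, let $J$ be the set of slots strictly between $x$ and $x'$, and $J'$ the set of slots strictly between $y$ and $y'$. Then $J\cup J'$ is a region with halves $J$ and $J'$.
\item Each remaining maximal interval of non-special slots is a region, called a \emph{gap}.
\end{enumerate}
A region of the first two kinds is straight or twisted according to its ribbon. Gaps are straight.
\end{defn}

There are at most $(2n^4)^b$ skeletons with $b$ ribbons. Because the phase is constant on a twisted ribbon, twisted regions have the following property.
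\begin{equation}
\label{eq:separate}
\parbox{0.85\textwidth}{Each half consists only of left slots or only of right slots, and there is a special slot $z$ such that one half occurs at times $\le z$ and the other at times $>z$.}
\end{equation}
Indeed, the closed intervals with endpoints $x,x'$ and $y,y'$ are each on one side and are separated in time, and $z$ may be taken to be the latest slot of the earlier one. For a special pair, $z$ is its earlier slot.

\begin{lem}
\label{lem:class}
Let $\Sigma$ be the skeleton of some signed pairing. A signed pairing $\pi$ has skeleton $\Sigma$ if and only if all of the following hold.
\begin{enumerate}[(a)]
\item Every special slot is used by $\pi$, and every pair of $\pi$ lies within one region.
\item In a straight region, the pairs are straight and non-crossing.
\item In a twisted region, the pairs joining the two halves are twisted, the other pairs are straight, and the pairs are non-crossing once the order of one half is reversed.
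\end{enumerate}
\end{lem}
\begin{proof}
These conditions are necessary, since the maximal runs of points outside the core are planar intervals.

Conversely, let $\Sigma$ be the skeleton of $\pi_0$, and let $\pi$ satisfy (a)--(c). Let $\pi^\circ$ consist of the pairs of $\pi$ that join the two halves of a region. The remaining points of $\pi$ form planar intervals. Observe that two special slots from the same pair, or from different ribbons, are consecutive in $\pi^\circ$ exactly when no special slot lies between them. The same is true in the core of $\pi_0$.

It follows that $\pi^\circ$ has no straight pair of consecutive points. For special pairs this is inherited from $\pi_0$, and any other straight pair of $\pi^\circ$ encloses the last pair of its ribbon. Hence $\pi^\circ$ is the core of $\pi$.

By (b) and (c), the pairs of $\pi^\circ$ attached to one ribbon of $\Sigma$ follow one another, from its first pair to its last. In the twisted case they have constant phase, by monotonicity. By the observation above, the first pair of one ribbon follows the last pair of another in $\pi^\circ$ exactly when it does so in the core of $\pi_0$. Thus $\pi$ has skeleton $\Sigma$.
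\end{proof}

\section{Comparison with Fock Space Bi-Matrix Models}
\label{sec:fock}

In this section the $D_j(N)$ are only assumed to be bounded in norm. The $X_k=X_k(N)$ are independent centred Gaussian self-adjoint matrices with
\begin{equation}
\label{eq:cov}
\bE\big[(X_k)_{ij}(X_k)_{i'j'}\big]=\tfrac1N\big(\delta_{ij'}\delta_{ji'}+\theta_k\delta_{ii'}\delta_{jj'}\big),\qquad \theta_k\in[-1,1].
\end{equation}
Their joint law for different $N$ is arbitrary.

\begin{cons}
\label{cons:fock}
Let $H_N^\circ$ have orthonormal basis $\{h^k_{ij}\}_{k\le m,\ i,j\le N}$, and let $H_N=H_N^\circ\oplus\bC h_0$ for a unit vector $h_0$. On $\X_N=L^2_N\otimes\F(H_N)$ consider the operators of \cite[Theorem 5.1]{S2015},
\[
L_k=\frac1{\sqrt N}\sum_{i,j}L(E_{ij})\otimes l(h^k_{ij}),\qquad R_k=\frac1{\sqrt N}\sum_{i,j}R(E_{ij})\otimes r(h^k_{ij}).
\]
For $P\in\cP$, let $P_N^\F$ be the value of $P$ at $(L_k+L_k^*,\ R_k+R_k^*,\ L(D_j)\otimes1,\ R(D_j)\otimes1,\ \Pi_N\otimes1)$.
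\end{cons}

The $L_k$ and $R_k$ are isometries. Give $H_N^\circ$ the conjugation $\overline{h^k_{ij}}=h^k_{ji}$, and put $s(h)=l(h)+l^*(\overline h)$ and $s'(h)=r(h)+r^*(\overline h)$. Then $L_k+L_k^*$ and $R_k+R_k^*$ arise from $L(X_k)$ and $R(X_k)$ by replacing the entry $(X_k)_{ij}$ with $N^{-1/2}s(h^k_{ij})$ and $N^{-1/2}s'(h^k_{ij})$ respectively. We will use the standard identities
\begin{equation}
\label{eq:fields}
[s(g),s'(h)]=0,\qquad s(h)\Omega=s'(h)\Omega .
\end{equation}

\begin{thm}
\label{thm:compare}
For every $P\in\cP$ and every constant sequence of unit vectors $w_N\in L^2_N$, almost surely
\begin{enumerate}
\item $\langle P_Nw_N,w_N\rangle-\langle P_N^\F(w_N\otimes\Omega),w_N\otimes\Omega\rangle\to0$, and
\item $\limsup_N\big(\|P_N\|-\|P^\F_N\|\big)\le0$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Wick expansion.} The projection $\Pi_N$ is the average of $L(W)R(W^*)$ over the $N^2$ products $W$ of powers of the clock and shift matrices. In both models, left operators commute with right operators. Hence there are $\nu,M\ge1$, independent of $N$, such that
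\[
P_N=\sum_\alpha c_\alpha Z^\ell_\alpha Z^r_\alpha,\qquad\sum_\alpha|c_\alpha|\le M .
\]
Here $Z_\alpha^\ell$ is a product of operators $L(A)$ with $A$ a constant contraction and of at most $\nu$ operators $L(X_k)$, and $Z^r_\alpha$ is a similar product on the right. Replacing the Gaussian entries as above turns this expression into $P_N^\F$.

Expand $P_N^q$ as a sum over $\boldsymbol\alpha=(\alpha_1,\ldots,\alpha_q)$ with coefficients $c_{\boldsymbol\alpha}=\prod_tc_{\alpha_t}$. Place the Gaussian factors of $Z^\ell_{\alpha_t}$ and $Z^r_{\alpha_t}$, in order, in the first left and first right slots of the $t$-th block. For a unit vector $w\in L^2_N$, the corresponding term of $\langle P_N^qw,w\rangle$ has the form $c_{\boldsymbol\alpha}\tr(w^*uwv)$, in which the Gaussian matrices occur in the order $\prec$. Wick's formula gives
\[
\bE\langle P_N^qw,w\rangle=\sum_{\boldsymbol\alpha}c_{\boldsymbol\alpha}\sum_\pi\val(\boldsymbol\alpha,\pi).
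\]
Here $\pi$ runs over the signed pairings of the occupied slots, with straight and twisted pairs contributing the first and second terms of \eqref{eq:cov} respectively.

Suppose $\pi$ has $e$ pairs. Up to a factor of modulus at most one, $\val(\boldsymbol\alpha,\pi)$ is $N^{-1-e}$ times a product over the faces. Each face contributes the trace $\Tr$ of a product of the constant matrices at its corners, some of them transposed. These matrices are contractions, apart from one occurrence each of $w$ and $w^*$, and $\Tr(w^*w)=N$. By the Cauchy--Schwarz inequality each face contributes at most $N$. Therefore
\begin{equation}
\label{eq:crude}
|\val(\boldsymbol\alpha,\pi)|\le N^{-\gamma(\pi)} .
\end{equation}

\emph{Summing over one skeleton.} Fix a skeleton $\Sigma$ with $b$ ribbons. Let $v(\Sigma)$ be the part of the Wick expansion coming from pairings with skeleton $\Sigma$. We claim that
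\begin{equation}
\label{eq:product}
v(\Sigma)=\langle B_1\cdots B_q\,\eta,\eta\rangle
\end{equation}
for a unit vector $\eta$ and operators $B_t$ such that $\|B_t\|\le4^\nu M$ for all $t$, and $\|B_t\|\le\|P_N^\F\|$ whenever the $t$-th block has no special slot.

Give each region $E$ its own copy $\F_E$ of $\F(H_N^\circ)$. We work on $L^2_N\otimes\bigotimes_E\F_E$, with $\eta=w\otimes\Omega\otimes\cdots\otimes\Omega$. Let $T$ be the contraction on $\F(H_N^\circ)$ defined by
\[
T\Omega=\Omega,\qquad T(g_1\otimes\cdots\otimes g_i)=\Theta g_i\otimes\cdots\otimes\Theta g_1,\qquad\text{where }\Theta h^k_{ij}=\theta_kh^k_{ji}.
\]
The operator $B_t$ is obtained from $\sum_\alpha c_\alpha Z_\alpha^\ell Z^r_\alpha$ in three steps.
\begin{itemize}
\item Discard the terms that leave a special slot of the $t$-th block unoccupied.
\item Replace a Gaussian factor whose slot is in the region $E$ by $L_k+L_k^*$ or $R_k+R_k^*$, acting on $L^2_N\otimes\F_E$.
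\item For each twisted region $E$ whose slot $z$ from \eqref{eq:separate} is in the $t$-th block, insert $T$, acting on $\F_E$, directly after the factor in slot $z$.
\end{itemize}

To verify \eqref{eq:product}, fix $\boldsymbol\alpha$ and expand in matrix units. The vacuum expectation factors over the regions. In a straight region, \eqref{eq:fields} rewrites the product of fields applied to $\Omega$ as the product of left fields $s(\cdot)$ in the order $\prec$. Its vacuum expectation is the sum over non-crossing pairings, with weights given by the first term of \eqref{eq:cov}.

In a twisted region, \eqref{eq:separate} and \eqref{eq:fields} show that the expectation is $\langle TY_2\Omega,Y_1^*\Omega\rangle$. Here $Y_1$ and $Y_2$ are the $\prec$-ordered products of left fields over the earlier and later halves. Recall that $s(g_1)\cdots s(g_i)\Omega$ is a sum over the non-crossing partial pairings in which no pair encloses an unpaired point. Each term is the product of the pair weights times the tensor product of the unpaired vectors. Because $T$ reverses tensors, the inner product matches the unpaired points of the two halves in increasing order on both. The resulting weights are given by the second term of \eqref{eq:cov}. We have obtained exactly the pairings described in Lemma \ref{lem:class}, with their Wick weights. This proves \eqref{eq:product}.

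The bound $\|B_t\|\le4^\nu M$ is clear. If the $t$-th block has no special slot, then all its left slots lie in one region $E$ and all its right slots lie in one region $E'$. If $E=E'$, then $B_t$ is an amplification of the restriction of $P^\F_N$ to $L^2_N\otimes\F(H^\circ_N)$. If $E\neq E'$, it is an amplification of the restriction of $P^\F_N$ to the invariant subspace $L^2_N\otimes\F(H_N^\circ)\otimes h_0\otimes\F(H_N^\circ)$. The claim follows.

\emph{Proof of (1).} Take $q=1$. The empty skeleton has a single gap and contributes $\langle P_N^\F(w\otimes\Omega),w\otimes\Omega\rangle$. The other pairings contribute $O(1/N)$ by Lemma \ref{lem:ribbons} and \eqref{eq:crude}. As a function of the underlying standard Gaussian variables, $\langle P_Nw,w\rangle$ has gradient of norm $O\big(N^{-1/2}(1+\max_k\|X_k\|)^{2\nu}\big)$. Each moment of $\|X_k\|$ is bounded in $N$. The Gaussian Poincar\'e inequality in $L^4$ thus bounds the fourth central moment of $\langle P_Nw,w\rangle$ by $O(N^{-2})$, and the Borel--Cantelli lemma gives (1).

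\emph{Proof of (2).} Replacing $P$ by $P^*P$, we may assume $P=P^*$. Fix $\varepsilon\in(0,1)$, and put
\[
\rho=\|P^\F_N\|+\varepsilon,\qquad C=4^\nu M/\varepsilon,\qquad q=2\left\lceil\frac{3\log N}{\log(1+\varepsilon)}\right\rceil .
\]
At most $4b$ blocks contain special slots, so \eqref{eq:product} gives $|v(\Sigma)|\le C^{4b}\rho^q$. On the other hand, given $\boldsymbol\alpha$ and $\Sigma$, a pairing as in Lemma \ref{lem:class} is determined by which of its points open a pair. There are thus at most $2^n=4^{\nu q}$ such pairings. Lemma \ref{lem:ribbons} and \eqref{eq:crude} then give $|v(\Sigma)|\le(4^\nu M)^qN^{-b/12}\le C^q\rho^qN^{-b/12}$.

Since $q=O(\log N)$, there is a constant $b_0$ such that $C^q\le N^{b_0/24}$ for large $N$. Also $2n^4\le N^{1/24}$ for large $N$. Use the first bound on $v(\Sigma)$ when $b\le b_0$ and the second when $b>b_0$. For large $N$, uniformly in $w$,
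\[
|\bE\langle P_N^qw,w\rangle|\le\rho^q\Big(\sum_{b\le b_0}(2n^4C^4)^b+N^{b_0/24}\sum_{b>b_0}N^{-b/24}\Big)\le N\rho^q .
\]
Summing over an orthonormal basis of $L^2_N$ yields $\bE\|P_N\|^q\le N^3\rho^q$. By Markov's inequality, the event $\|P_N\|\ge(1+\varepsilon)\rho$ has probability at most $N^{-3}$. As $\|P^\F_N\|$ is bounded in $N$, (2) follows.
\end{proof}

\begin{rem}
The inequality in (2) can be strict. We have $(L(X_1)-R(X_1))\Pi_N=0$, whereas the corresponding Fock space operator sends $I_N\otimes h_0$ to a vector of norm $\sqrt2$. The next section shows that all such excess lies in the ideal generated by $\Pi_N\otimes1$.
\end{rem}

\section{Two-Faced Toeplitz Systems}
\label{sec:toeplitz}

From now on, the constant matrices satisfy the hypothesis of Theorem \ref{thm:main}. Let $\A_\ell$ and $\A_r$ be the commuting unital C$^*$-algebras on $K$ generated by the $d_j^\ell$ and by the $d^r_j$. Let $\cC=C^*(\A_\ell,\A_r,\Pi_\xi)$ and $\varphi=\langle\,\cdot\,\xi,\xi\rangle$.

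\begin{lem}
\label{lem:min}
There is a $*$-homomorphism $\cC\to\A_\ell\otimes_{\min}\A_r$ that sends $\Pi_\xi$ to $0$ and is the canonical inclusion on $\A_\ell$ and on $\A_r$.
\end{lem}
\begin{proof}
The algebra $\A_\ell$ acts faithfully on an ultraproduct of the spaces $\bC^N$ of columns, and $\A_r$ acts faithfully on the corresponding ultraproduct of rows. The maps $u\otimes v\mapsto\sqrt N\,uv$ embed the tensor product of these spaces isometrically in the ultraproduct of the $L^2_N$, intertwining the actions. Since $|\tr(\sqrt N\,uv)|\le N^{-1/2}\|u\|\|v\|$, the projection vanishes on the image.
\end{proof}

\begin{defn}
A \emph{system} consists of a Hilbert space $\cH$, a unital representation of $\cC$ on $\cH$ in which $\Pi_\xi$ acts as $p$, a projection $p_0\le p$, and operators $L_k,R_k$ for $k\le m$. We require, for all $a\in\A_\ell$ and $b\in\A_r$, that
\begin{enumerate}[(T1)]
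\item $L_k^*aL_j=\delta_{kj}\varphi(a)1$ and $R_k^*bR_j=\delta_{kj}\varphi(b)1$,
\item $[L_k,b]=[R_k,a]=[L_k,R_j]=0$,
\item $[L_k^*,R_j]=\delta_{kj}p_0$, and hence $[R_j^*,L_k]=\delta_{kj}p_0$,
\item $paL_k=pbR_k=0$.
\end{enumerate}
The operators $s_k^\ell=L_k+L_k^*$ and $s_j^r=R_j+R_j^*$ then commute. We write $P^\cH$ for the value of $P\in\cP$ at $(s^\ell_k,s^r_k,d^\ell_j,d^r_j,p)$.

A \emph{vacuum subspace} is a closed $\cC$-invariant subspace $W$ that is annihilated by all $L_k^*$ and $R_k^*$, and on which $p=p_0$. The closed span of the vectors $P^\cH w$ with $P\in\cP$ and $w\in W$ is denoted $[\cP W]$.
\end{defn}

\begin{exam}
\label{exam:systems}
The space $\K$ is a system with $p_0=p=\Pi_\xi$, and $K$ is a vacuum subspace. Lemma \ref{lem:min} guarantees that $\cC$ acts on the summands with $n\ge1$.

Any ultraproduct $\X_\omega$ of the spaces $\X_N$ is also a system, with $p=(\Pi_N\otimes1)_N$ and $p_0=(\Pi_N\otimes P_\Omega)_N$. Indeed, direct computation gives
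\[
L_k^*L(A)L_j=R_k^*R(A)R_j=\delta_{kj}\tr(A),\qquad[L_k^*,R_j]=\delta_{kj}\Pi_N\otimes P_\Omega,
\]
and (T2) is immediate. Moreover,
\[
(\Pi_N\otimes1)L(A)L_k(Z\otimes\zeta)=N^{-3/2}\sum_{i,j}(ZA)_{ji}\,I_N\otimes h^k_{ij}\otimes\zeta,
\]
so $\|(\Pi_N\otimes1)L(A)L_k\|\le\|A\|/N$. The same bound holds on the right, which gives (T4). The ultraproduct of the spaces $L^2_N\otimes\Omega$ is a vacuum subspace of $\X_\omega$.
\end{exam}

\begin{lem}
\label{lem:vacuum}
\begin{enumerate}
\item For each $Q\in\cP$ there is a polynomial $E(Q)$ in $d^\ell_j,d^r_j,\Pi_\xi$ such that, in every system, the compression of $Q^\cH$ to any vacuum subspace $W$ is $E(Q)|_W$.
\item The space $[\cP W]$ is the smallest closed subspace that contains $W$ and reduces all the operators of the system.
\item We have $\|P^\cH|_{[\cP W]}\|\le\lambda$ if and only if $E(Q^*(\lambda^2-P^*P)Q)$ is positive on $W$ for all $Q\in\cP$.
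\end{enumerate}
In particular, let $W$ and $W'$ be vacuum subspaces of two systems, and suppose each element of $\cC$ that vanishes on $W'$ vanishes on $W$. Then the norm of $P$ on $[\cP W]$ is at most its norm on $[\cP W']$.
\end{lem}
\begin{proof}
Call a vector \emph{normal of degree $i+i'$} if it has the form
\[
(a_1L_{k_1}\cdots a_iL_{k_i})(b_1R_{j_1}\cdots b_{i'}R_{j_{i'}})\,cw,
\]
where $w\in W$ and the $a$'s, $b$'s, and $c$ are polynomials in the generators of $\A_\ell$, $\A_r$, and $\cC$ respectively. The two brackets commute. The generators of $\A_\ell$ and $\A_r$ preserve normal vectors and their degrees, while $L_k$ and $R_k$ raise the degree by one. By (T4), $p$ and $p_0$ annihilate normal vectors of positive degree.

Next consider $L_k^*$. If $i\ge1$, it removes $a_1L_{k_1}$ and multiplies by $\delta_{kk_1}\varphi(a_1)$. If $i=0$, move $L_k^*$ to the right using (T2) and (T3). By (T4), only the last commutator survives, and it replaces $b_{i'}R_{j_{i'}}c$ by $\delta_{kj_{i'}}b_{i'}\Pi_\xi c$. In degree zero the result is $0$. Thus $L_k^*$, and likewise $R_k^*$, lowers the degree by one.

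These rules do not depend on the system, and normal vectors of positive degree are orthogonal to $W$. This proves (1). The span of the normal vectors is invariant under all the operators. It lies in $[\cP W]$ by induction on the degree, since $L_k=s^\ell_k-L_k^*$ and $R_k=s_k^r-R_k^*$. This proves (2).

The condition in (3) says that $P^\cH$ has norm at most $\lambda$ on each cyclic subspace $[\cP w]$ with $w\in W$. These subspaces are reducing and span $[\cP W]$, so (3) follows. The last assertion follows from (3).
\end{proof}

\begin{lem}
\label{lem:wold}
Let $\cH$ be a system with $p=0$. Then there is a system $\cH'$ with $p=0$ and a vacuum subspace $W$ such that $\cH'=[\cP W]$ and $\|P^\cH\|\le\|P^{\cH'}\|$ for all $P\in\cP$.
\end{lem}
\begin{proof}
Let $K_\ell$ be the GNS space of $(\A_\ell,\varphi)$. Put $\cH_i=(K_\ell\otimes\bC^m)^{\otimes i}\otimes\cH$ and $\cH^+=\bigoplus_{i\ge0}\cH_i$. Let $\A_\ell$ act on the first tensor factor of each summand, and let $\A_r$ and $R_k$ act on $\cH$. Define $L_k^+\eta=\hat1\otimes e_k\otimes\eta$. By Lemma \ref{lem:min}, this is a system with $p=0$.

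By (T1), there are isometries $V_i:\cH_i\to\cH$ given by
\[
V_i(\hat a_1\otimes e_{k_1}\otimes\cdots\otimes\hat a_i\otimes e_{k_i}\otimes\eta)=a_1L_{k_1}\cdots a_iL_{k_i}\eta .
\]
Since $p_0=0$, they intertwine $\cC$, $R_k$, and $R_k^*$. They also satisfy $V_{i+1}L_k^+=L_kV_i$ and $V_i(L_k^+)^*=L_k^*V_{i+1}$. The projections $Q_i=V_iV_i^*$ decrease from $Q_0=1$ to a projection $Q_\infty$, and $Q_{i+1}L_k=L_kQ_i$. For $M\ge1$, define $U_M:\cH\to\cH^+$ by
\[
U_M=\sum_{i\ge0}V_i^*(Q_i-Q_{i+1})+\frac1{\sqrt M}\sum_{i=1}^MV_i^*Q_\infty .
\]
This is an isometry, and it intertwines $\cC$, $R_k$, and $R_k^*$. The first sum also intertwines $L_k$ with $L_k^+$, and $L_k^*$ with $(L_k^+)^*$. The second sum does so up to two boundary terms, each of norm at most $M^{-1/2}$. Letting $M\to\infty$ gives $\|P^\cH\|\le\|P^{\cH^+}\|$.

Now apply the same construction on the right to $\cH^+$, and call the result $\cH'$. The original copy $W$ of $\cH$ is a vacuum subspace of $\cH'$, and $\cH'=[\cP W]$ by Lemma \ref{lem:vacuum}(2).
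\end{proof}

\begin{cor}
\label{cor:dominate}
For all $P\in\cP$, we have $\|P^\K\|=\|P^\K|_{[\cP K]}\|$, and $\|P^\cH\|\le\|P^\K\|$ for every system $\cH$ with $p=0$.
\end{cor}
\begin{proof}
The algebra $\cC$ acts faithfully on $K$. Lemmas \ref{lem:vacuum} and \ref{lem:wold} therefore give $\|P^\cH\|\le\|P^\K|_{[\cP K]}\|$ whenever $p=0$ on $\cH$. This applies in particular to $\cH=\K\ominus[\cP K]$.
\end{proof}

The random matrices only see the semicircular operators, and not the $L_k$ and $R_k$ separately. The following lemma bridges this difference.

\begin{lem}
\label{lem:ideal}
Let $\cH$ be any system, and let $\B$ be the norm closure of $\{P^\cH\mid P\in\cP\}$. If $\sigma$ is a representation of $\B$ with $\sigma(p)=0$, then $\|\sigma(P^\cH)\|\le\|P^\K\|$ for all $P\in\cP$.
\end{lem}
\begin{proof}
Let $\T\supseteq\B$ be the C$^*$-algebra generated by all the operators of the system. Let $\I_\B$ and $\I_\T$ be the closed ideals generated by $p$ in $\B$ and in $\T$. A faithful representation of $\T/\I_\T$ is a system with $p=0$. By Corollary \ref{cor:dominate}, it thus suffices to prove that $\B\cap\I_\T=\I_\B$.

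Let $Y_i$ be the span of the operators $xypT$ with $T\in\T$, where $x$ is a word in $\A_\ell$ and the $s^\ell_k$, $y$ is a word in $\A_r$ and the $s^r_k$, and there are at most $i$ semicircular factors in total. Put $Y_{-1}=0$. We show by induction that $L_k^*Y_i\subseteq Y_{i-1}$. If $x=as_j^\ell x'$, then
\[
L_k^*xypT=\delta_{kj}\varphi(a)x'ypT+L_k^*aL_j^*x'ypT,
\]
which lies in $Y_{i-1}$ by the inductive hypothesis. If $x=a\in\A_\ell$, move $L_k^*$ through $y$. This produces $yL_k^*apT=0$, together with terms $y'p_0T'=y'p(p_0T')\in Y_{i-1}$. By symmetry, $R_k^*Y_i\subseteq Y_{i-1}$ as well.

Hence the closure of $\bigcup_iY_i$ is a two-sided ideal of $\T$ containing $p$. So $\I_\T$ lies in the closed span of $\I_\B\T$. An approximate unit $(u_\lambda)$ of $\I_\B$ therefore satisfies $u_\lambda z\to z$ for all $z\in\I_\T$. If also $z\in\B$, then $u_\lambda z\in\I_\B$, and so $z\in\I_\B$.
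\end{proof}

\section{Strong Asymptotic Bi-Freeness}
\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for the Gaussian matrices \eqref{eq:cov}]
We begin with the lower bound. Let $0\le\lambda<\|P^\K\|$. By Corollary \ref{cor:dominate} and Lemma \ref{lem:vacuum}, there is a $Q\in\cP$ such that, with $G=Q^*(\lambda^2-P^*P)Q$, the self-adjoint element $E(G)\in\cC$ is not positive. The constant matrices converge strongly, so there are $\delta>0$ and constant unit vectors $w_N\in L^2_N$ with $\mathrm{Re}\langle E(G)_Nw_N,w_N\rangle\le-\delta$ for large $N$. Applying Lemma \ref{lem:vacuum}(1) in every $\X_\omega$ shows that
\[
\limsup_N\,\langle G_N^\F(w_N\otimes\Omega),w_N\otimes\Omega\rangle\le-\delta .
\]
By Theorem \ref{thm:compare}(1), almost surely $\langle G_Nw_N,w_N\rangle<0$ for large $N$. This forces $\|P_N\|>\lambda$. The same reasoning with $w_N=I_N$ shows that, almost surely,
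\begin{equation}
\label{eq:moments}
\langle P_NI_N,I_N\rangle\to\varphi(E(P))=\langle P^\K\xi,\xi\rangle .
\end{equation}

Fix a sample for which the lower bound, \eqref{eq:moments}, and Theorem \ref{thm:compare}(2) hold for all $P$ with rational complex coefficients. By continuity they then hold for all $P$. Fix a free ultrafilter $\omega$, and let $\G$ be the ultraproduct of the spaces $L_N^2$. By Theorem \ref{thm:compare}(2), the representation $P\mapsto(P_N)_N$ on $\G$ factors through the algebra $\B$ of the system $\X_\omega$.

Let $\G_1$ be the cyclic subspace generated by $(I_N)_N$. By \eqref{eq:moments}, the representation on $\G_1$ is equivalent to a subrepresentation of $\K$. The projection $(\Pi_N)_N$ has rank one and range in $\G_1$, so it vanishes on $\G_1^\perp$. Thus Lemma \ref{lem:ideal} applies on $\G_1^\perp$. It follows that $\lim_\omega\|P_N\|\le\|P^\K\|$. As $\omega$ was arbitrary, the proof is complete.
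\end{proof}

The passage to Wigner matrices follows the method of \cite{BvH2024} and uses two known results.

The first is \cite[Theorem 2.6]{BvH2024}. Let $Y=Z_0+\sum_iZ_i$ be a self-adjoint $d\times d$ matrix, where $Z_0$ is constant and the $Z_i$ are independent, centred, self-adjoint, and of norm at most $\kappa$. Let $Y'$ be the Gaussian matrix with the same mean and covariance. Put $\sigma^2=\|\bE(Y-Z_0)^2\|$ and $\sigma_*^2=\sup_{\|v\|=\|v'\|=1}\bE|\langle(Y-Z_0)v,v'\rangle|^2$. Then, outside an event of probability $de^{-t}$, the Hausdorff distance between the spectra of $Y$ and $Y'$ is at most a universal constant times $\sigma_*t^{1/2}+\kappa^{1/3}\sigma^{2/3}t^{2/3}+\kappa t$.

The second is the linearization theorem \cite[Theorem 2.2]{HT2005}. Let $(x_i)$ and $(y_i)$ be self-adjoint tuples. If the pencils $a_0\otimes1+\sum a_i\otimes x_i$ and $a_0\otimes1+\sum a_i\otimes y_i$ have the same spectrum for all self-adjoint matrices $a_i$, then $x_i\mapsto y_i$ extends to an isomorphism of the unital C$^*$-algebras they generate.

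\begin{proof}[Proof of Theorem \ref{thm:main} in general]
The diagonal of a Wigner matrix tends to zero in norm almost surely. We may therefore take the $x_{ii}$ to be independent random signs times $\sqrt{1+\theta}$, so that \eqref{eq:cov} holds.

Suppose first that the entries are bounded, and let $Y$ be a fixed self-adjoint pencil in the tuple of Theorem \ref{thm:main}. It has $d=O(N^2)$. Taking one summand for each independent entry gives $\kappa=O(N^{-1/2})$ and $\sigma=O(1)$. For unit vectors $v,v'$, we have $\langle(Y-Z_0)v,v'\rangle=\sum_k\Tr(X_kB_k)$, where the constant matrices $B_k$ have trace norm $O(1)$. Hence $\sigma_*=O(N^{-1/2})$.

Taking $t=5\log N$ shows that the spectra of $Y$ and $Y'$ are almost surely at Hausdorff distance $o(1)$. By the Gaussian case, the spectrum of $Y$ then converges to that of the limiting pencil. Almost surely this holds for a countable dense set of pencils, and so for all pencils. The linearization theorem, applied in every ultraproduct, gives strong convergence.

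For unbounded entries, truncate and centre the real and imaginary parts separately. By the Bai--Yin theorem \cite[Chapter 5]{BS2010}, the discarded matrix almost surely has asymptotic norm at most twice the standard deviation of the discarded part of $x$. This tends to zero as the truncation level grows. After rescaling, the truncated matrices fall under the bounded case, and their limit does not depend on the level. The result follows.
\end{proof}

For many constant matrices, ordinary strong convergence is all that is needed. This includes the diagonal and the block constant matrices considered in \cite{S2015}, provided they converge strongly. Let $F$ be the distribution function of the semicircle law, and let $\psi=\exp(2\pi iF)$. The function $\psi$ is continuous and is injective on $(-2,2)$, and it sends a semicircular variable to a Haar unitary.

\begin{cor}
\label{cor:standard}
Let $m\ge2$. Suppose the $D_j(N)$ converge strongly, and in distribution with respect to $\tr$, to generators of a nuclear C$^*$-algebra $A$ with a faithful trace $\tau$. Then the tuple in Theorem \ref{thm:main} almost surely converges strongly to the left and right multiplications on $L^2(A*\Gamma_m)$, together with the projection onto $1$.
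\end{cor}
\begin{proof}
Let $K_0=L^2(A,\tau)$. In any ultraproduct of the $L^2_N$, the cyclic subspace of $(I_N)_N$ for the constant matrices is $K_0$. On its complement the projection vanishes, and the actions factor through $A\otimes_{\max}A^\op=A\otimes_{\min}A^\op$. They do so faithfully, by the proof of Lemma \ref{lem:min}. Thus Theorem \ref{thm:main} applies with $K=K_0\oplus(K_0\otimes K_0)$.

Let $\K_0=[\cP K_0]=L^2(A*\Gamma_m)$. The system $\K\ominus\K_0$ has $p=0$. By nuclearity and Lemmas \ref{lem:vacuum} and \ref{lem:wold}, its norms are dominated by those of the system $\K_0\otimes\K_0$. In that system the left operators act on the first factor, the right operators act on the second, $p=0$, and $K_0\otimes K_0$ is a vacuum subspace.

It remains to dominate $\K_0\otimes\K_0$ by $\K_0$. The unitaries $u_k=\psi(s_k)$ are free Haar unitaries that generate the same von Neumann algebra as the semicircular variables $s_k$. Put $v_i=u_1^iu_2^i$. If $x$ is a non-trivial reduced word in the centred elements of $A$ and the powers of the $u_k$, then for large $i$ the element $v_i^*xv_i$ is a reduced word beginning with $u_2^{-i}$. By density, $\tau(v_i^*xv_iy)\to\tau(x)\tau(y)$ and $\tau(v_ix)\to0$ for all $x,y\in A*\Gamma_m$. So the vector states of the $v_i\in\K_0$ converge on $\cP$ to the state of the cyclic vector $1\otimes1\in\K_0\otimes\K_0$. This gives the required domination.
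\end{proof}

Taking $A=\bC$ gives the strong form of \cite[Theorems 4.10 and 4.11]{S2015}, for every real covariance matrix, singular or not.

\begin{cor}
\label{cor:clt}
Let $m\ge2$, let $I$ and $J$ be disjoint finite sets, and let $h_a\in\bR^m$ for $a\in I\sqcup J$. Put $X^a=\sum_kh_a(k)X_k(N)$. Then $(\{L(X^i)\}_{i\in I},\{R(X^j)\}_{j\in J},\Pi_N)$ almost surely converges strongly to
\[
\big(\{l(h_i)+l^*(h_i)\}_{i\in I},\ \{r(h_j)+r^*(h_j)\}_{j\in J},\ P_\Omega\big)
\]
on $\F(\bC^m)$. This is the bi-free central limit distribution with covariance $[\langle h_a,h_{a'}\rangle]$.
\end{cor}

\begin{cor}
\label{cor:haar}
Theorem \ref{thm:main} and Corollary \ref{cor:standard} hold for independent Haar unitary matrices $U_k$ in place of the $X_k$, with $\psi(s^\ell_k)$ and $\psi(s^r_k)$ in place of $s^\ell_k$ and $s^r_k$. In particular, for $m\ge2$, the tuple $(L(U_k),R(U_k),\Pi_N)$ almost surely converges strongly to the left and right translations by the generators of $\bF_m$ on $\ell^2(\bF_m)$, together with the projection onto $\delta_e$.
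\end{cor}
\begin{proof}
We use the coupling of Collins and Male \cite{CM2014}. Write $U_k=V\mathrm{diag}(e^{2\pi it_j})V^*$, where $0\le t_1\le\cdots\le t_N<1$ and $V$ is Haar distributed and independent of the $t_j$. Put $X_k=V\mathrm{diag}(\lambda_j)V^*$, where $\lambda_1\le\cdots\le\lambda_N$ is an independent GUE spectrum. The $X_k$ are then independent and satisfy \eqref{eq:cov} with $\theta_k=0$.

Almost surely both empirical distribution functions converge uniformly, so $\max_j|t_j-F(\lambda_j)|\to0$. Thus $\|U_k-\psi(X_k)\|\to0$. Finally, $L(\psi(X_k))=\psi(L(X_k))$ and $R(\psi(X_k))=\psi(R(X_k))$, and strong convergence is preserved by continuous functional calculus.
\end{proof}

The next statement is \cite[Conjecture 1.1]{HJK2026}, without the bound on the operator norm of $Z$ that is imposed there. The case $m=1$ of the conjecture is immediate from the spectral theorem.

\begin{cor}
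\label{cor:AO}
Let $m\ge2$ and $\alpha\in\bC[\bF_m]\otimes\bC[\bF_m]$. Let $\alpha_N$ be the value of $\alpha$ when the generators of the two copies of $\bF_m$ are sent to the $L(U_k)$ and to the $R(U_k)$. Almost surely,
\[
\inf_{i}\ \limsup_{N\to\infty}\ \sup\big\{\|\alpha_NZ\|_2\ \big|\ \|Z\|_2\le1,\ \tr(Z^*g(U))=0\text{ for all }|g|\le i\big\}\le\|\alpha\|_{C^*_\lambda(\bF_m)\otimes_{\min}C^*_\lambda(\bF_m)} .
\]
\end{cor}
\begin{proof}
The operator $q_{i,N}=\sum_{|g|\le i}L(g(U))\Pi_NL(g(U))^*$ annihilates every $Z$ in the supremum. So the supremum is at most $\|\alpha_N(1-q_{i,N})\|$. By Corollary \ref{cor:haar}, this converges to $\|\alpha_\infty(1-q_i)\|$, where $\alpha_\infty$ is the limiting operator on $\ell^2(\bF_m)$ and $q_i$ is the projection onto the words of length at most $i$. As $i\to\infty$, these norms decrease to the essential norm of $\alpha_\infty$. By the theorem of Akemann and Ostrand \cite{AO1975}, that is at most the minimal tensor norm of $\alpha$.
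\end{proof}

\begin{rem}
By \cite[Theorem 1.3(1)]{HJK2026}, it follows that the random embedding of $L(\bF_m)$ into a matrix ultraproduct is almost surely weakly coarse. We make no claim about the stronger conjecture of \cite{HJK2026} that this embedding is existential.
\end{rem}

\section{Central Limit Distributions with Strong Matrix Models}
\label{sec:range}

Left and right multiplications commute, so random pairs of self-adjoint matrices cannot produce non-real covariances. We end by determining what is possible with arbitrary matrices. Let $I$ and $J$ be disjoint finite sets, let $|I\sqcup J|<\dim H<\infty$, and let $h_a\in H$ for $a\in I\sqcup J$. On $\F=\F(H)$, put $S_i=l(h_i)+l^*(h_i)$ for $i\in I$ and $S_j=r(h_j)+r^*(h_j)$ for $j\in J$. Every positive semi-definite covariance matrix arises in this way.

\begin{thm}
The tuple $(\{S_a\}_{a\in I\sqcup J},P_\Omega)$ is the strong limit of a sequence of tuples of matrices if and only if $\langle h_a,h_{a'}\rangle$ is real whenever $a,a'\in I$ or $a,a'\in J$.
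\end{thm}
\begin{proof}
Suppose $a,a'\in I$ and $\langle h_a,h_{a'}\rangle\notin\bR$. Then $h_a+ih_{a'}$ and $h_a-ih_{a'}$ have different norms. So one of the operators $S_a\pm iS_{a'}$ has the form $z=l(f)+l^*(f')$ with $\|f\|>\|f'\|$. The operator $l^*(f)z=\|f\|^2+l^*(f)l^*(f')$ is invertible, but $l^*(f)$ is not. Hence $z^*z$ is invertible and $zz^*$ is not. This is impossible for a strong limit of matrices, since $Z^*Z$ and $ZZ^*$ have the same spectrum for every square matrix $Z$. The case $a,a'\in J$ is identical.

For the converse, it suffices to embed $\B=C^*(1,S_a,P_\Omega)$ in a norm ultraproduct of matrix algebras. Let $\D=C^*(1,\{S_i\}_{i\in I})\otimes_{\min}C^*(1,\{S_j\}_{j\in J})$. Each factor is generated by a semicircular family with real covariance, so $\D$ has such an embedding by \cite{BC2022}. Choose a unit vector $h_0$ orthogonal to all the $h_a$. Restriction to $\F(h_0^\perp)\otimes h_0\otimes\F(h_0^\perp)$ gives a $*$-homomorphism $\beta:\B\to\D$ with $\beta(P_\Omega)=0$.

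Choose a continuous path of unitaries $(V_t)_{t\in[0,1]}$ on $H$ with $V_0=1$ and $V_1h_j\perp h_i$ for all $i\in I$ and $j\in J$. Represent $\D$ on $\F\otimes\F$ by $\sigma_t(x\otimes y)=x\otimes\F(V_t)y\F(V_t)^*$, where $\F(V_t)$ is the second quantization. The path $\sigma_t$ is pointwise norm continuous. Define an isometry $\Delta:\F\to\F\otimes\F$ by
\[
\Delta(g_1\otimes\cdots\otimes g_n)=\frac1{\sqrt{n+1}}\sum_{k=0}^n(g_1\otimes\cdots\otimes g_k)\otimes(g_{k+1}\otimes\cdots\otimes g_n).
\]
It intertwines $l(h),l^*(h),r(h),r^*(h)$ with $l(h)\otimes1,\ l^*(h)\otimes1,\ 1\otimes r(h),\ 1\otimes r^*(h)$ up to errors of size $O(n^{-1/2})$ in degree $n$. As $\dim H<\infty$, these errors are compact. Hence $(\sigma_t,\Delta\Delta^*)$ is a homotopy of odd Kasparov cycles, and $x-\Delta^*\sigma_0(\beta(x))\Delta$ is compact for all $x\in\B$.

Let $H_1=\mathrm{span}\{h_i\}_{i\in I}$ and $H_2=\mathrm{span}\{V_1h_j\}_{j\in J}$, which are orthogonal. Splitting off from each word its longest prefix from $H_1$ and its longest suffix from $H_2$ identifies $\F$ with a multiple of $\F(H_1)\otimes\F(H_2)$. So $\Delta^*\sigma_1(\cdot)\Delta$ is a compact perturbation of a representation of $\D$. Now $KK^1(\D,\bC)$ is homotopy invariant and coincides with the group of invertible extensions of $\D$ by the compact operators \cite[Sections 17 and 18]{Bl1998}. Therefore the extension $\Delta^*\sigma_0(\cdot)\Delta$ is stably trivial. That is, there are possibly degenerate representations $\sigma,\sigma'$ of $\D$ on separable spaces such that $(x\oplus\sigma\beta(x))-\sigma'\beta(x)$ is compact for all $x\in\B$.

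Let $\iota$ be a unital embedding of $\D\oplus\bC$, the algebra $\D$ with a new unit adjoined, in a norm ultraproduct $\M$ of matrix algebras. Let $\M$ act on the corresponding Hilbert space ultraproduct. After amplifying, there is a separable reducing subspace $\G_0$ on which $\iota$ is faithful with infinite multiplicity. Write $\iota=\iota_0\oplus\iota_1$ accordingly. Voiculescu's absorption theorem \cite{V1976} gives a unitary $U$ such that $U(\sigma'\oplus\iota_0)(y)U^*-\iota_0(y)$ is compact for all $y\in\D$. Then
\[
x\mapsto U\big(x\oplus\sigma\beta(x)\oplus\iota_0\beta(x)\big)U^*\oplus\iota_1\beta(x)
\]
is an injective $*$-homomorphism that differs from $\iota\beta$ by compact operators. Since $\M$ contains all compact operators, its range lies in $\M$. Cutting down by the image of the unit and passing to a subsequence yields the required matrices.
\end{proof}

\begin{rem}
When the whole covariance matrix is real, Corollary \ref{cor:clt} supplies the matrices explicitly. When some left-right covariance is not real, the proof above only shows that they exist.
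\end{rem}

\begin{thebibliography}{99}

\bibitem{AO1975} C. Akemann and P. Ostrand, \emph{On a tensor product C$^*$-algebra associated with the free group on two generators}, J. Math. Soc. Japan 27 (1975).

\bibitem{BS2010} Z. Bai and J. Silverstein, \emph{Spectral Analysis of Large Dimensional Random Matrices}, 2nd ed., Springer, 2010.

\bibitem{BBvH2023} A. Bandeira, M. Boedihardjo, and R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).

\bibitem{BC2022} S. Belinschi and M. Capitaine, \emph{Strong convergence of tensor products of independent G.U.E. matrices}, arXiv:2205.07695.

\bibitem{Bl1998} B. Blackadar, \emph{K-Theory for Operator Algebras}, 2nd ed., Cambridge University Press, 1998.

\bibitem{BoC2023} C. Bordenave and B. Collins, \emph{Norm of matrix-valued polynomials in random unitaries and permutations}, arXiv:2304.05714.

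\bibitem{BoC2024} C. Bordenave and B. Collins, \emph{Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations}, Invent. Math. 237 (2024).

\bibitem{BvH2024} T. Brailovskaya and R. van Handel, \emph{Universality and sharp matrix concentration inequalities}, arXiv:2201.05142.

\bibitem{BO2008} N. Brown and N. Ozawa, \emph{C$^*$-Algebras and Finite-Dimensional Approximations}, American Mathematical Society, 2008.

\bibitem{B2001} A. Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann. 319 (2001).

\bibitem{CMS2009} G. Chapuy, M. Marcus, and G. Schaeffer, \emph{A bijection for rooted maps on orientable surfaces}, SIAM J. Discrete Math. 23 (2009).

\bibitem{CGvH2024} C.-F. Chen, J. Garza-Vargas, and R. van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.

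\bibitem{CM2014} B. Collins and C. Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{GK2026} D. Gao and S. Kunnawalkam Elayavalli, \emph{Toeplitz exactness for strong convergence}, arXiv:2604.14106.

\bibitem{G2018} M. Gao, \emph{Non-Gaussian random matrix models for two-faced families of random variables having bi-free central limit distributions}, arXiv:1806.05399.

\bibitem{HT2005} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).

\bibitem{H2007} M. Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev. A 76 (2007).

\bibitem{HJK2026} B. Hayes, D. Jekel, and S. Kunnawalkam Elayavalli, \emph{Questions on the structure of random embeddings of $L(\bF_2)$}, arXiv:2606.02985.

\bibitem{MdlS2024} M. Magee and M. de la Salle, \emph{Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations}, arXiv:2409.03626.

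\bibitem{M2012} C. Male, \emph{The norm of polynomials in large random and deterministic matrices}, with an appendix by D. Shlyakhtenko, Probab. Theory Related Fields 154 (2012).

\bibitem{P2024} F. Parraud, \emph{The spectrum of a tensor of random and deterministic matrices}, arXiv:2410.04481.

\bibitem{Sh2026} D. Shlyakhtenko, \emph{Failure of strong convergence of matrices with fermionic entries}, arXiv:2606.28648.

\bibitem{S2015} P. Skoufranis, \emph{Some bi-matrix models for bi-free limit distributions}, arXiv:1506.01725.

\bibitem{V1976} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. 21 (1976).

\bibitem{V2014} D. Voiculescu, \emph{Free probability for pairs of faces I}, Comm. Math. Phys. 332 (2014).

\end{thebibliography}

\end{document}
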